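# Short closed geodesics on manifolds, orbifolds and Alexandrov spaces with curvature bounded below

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed Riemannian $n$-manifold with sectional curvature $\ge -1$ and diameter $\le D$ has a closed geodesic whose length is bounded in terms of $n$ and $D$ alone. No lower bound on the volume is assumed. In particular, in nonnegative curvature the shortest closed geodesic is at most $c(n)$ times as long as the diameter.

The same bounds hold for all odd-dimensional orbifolds and, with quasigeodesics in place of geodesics, for all compact Alexandrov spaces.

## 1. Summary of the results

By the theorem of Lyusternik and Fet, every closed Riemannian manifold has a closed geodesic of positive length. Guruprasad and Haefliger [10] extended this to compact orbifolds that are not developable, or whose fundamental group is finite or has an element of infinite order. Lange and Zwickler [11] extended it to all odd-dimensional compact orbifolds.

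These theorems say nothing about length. A question going back to Gromov (see [7], [14]) asks whether the length of a shortest closed geodesic on a closed $n$-manifold is at most a constant $c(n)$ times the diameter. This is elementary if the manifold is not simply connected, and it holds on the $2$-sphere [3], [13], [23].

In higher dimensions, Rotman [21] and Nabutovsky–Rotman [14] bounded the length under a lower bound for the sectional curvature, an upper bound for the diameter and a lower bound for the volume. Rotman [22] also bounded it in terms of a positive lower bound for the Ricci curvature. To our knowledge, a bound by the diameter was not known even in nonnegative sectional curvature. The difficulty is collapsing, and our first theorem removes the volume hypothesis.

All spaces below are connected and of dimension $n\ge1$, and closed geodesics have positive length.

**Theorem A.** *For each $n$ and $D$ there is a constant $C(n,D)$ such that every closed Riemannian $n$-manifold $M$ with sectional curvature $\ge-1$ and diameter $\le D$ has a closed geodesic of length at most $C(n,D)\operatorname{diam}M$.*

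*In particular, if the sectional curvature is nonnegative, there is a closed geodesic of length at most $C(n,1)\operatorname{diam}M$.*

The second assertion follows from the first by scaling. Theorem A is a special case of the next result, proved in 5.2.

**Theorem B.** *Every compact $n$-dimensional Alexandrov space $X$ with curvature $\ge-1$ and diameter $\le D$ has a closed quasigeodesic of length at most $C(n,D)\operatorname{diam}X$.*

Quasigeodesics are defined in 2.3; on a Riemannian manifold they are the geodesics. They cannot be replaced by geodesics in Theorem B, since a typical convex surface has no closed geodesic [9]. Pogorelov [20] found closed quasigeodesics on convex surfaces. For general Alexandrov spaces we know of no earlier existence theorem, even without a length bound.

For orbifolds we obtain closed geodesics in the sense of [10]. A *stratum* is a connected component of the set of points whose isotropy group fixes a tangent subspace of a given dimension. The regular part counts as a stratum. The following theorem is proved in 5.3.

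**Theorem C.** *Let $Q$ be a compact Riemannian $n$-orbifold with sectional curvature $\ge-1$ and diameter $\le D$. Then $Q$ has a closed geodesic of length at most $C'(n,D)\operatorname{diam}Q$ in each of the following cases:*

1. *some stratum has odd dimension, for instance if $n$ is odd;*
2. *some stratum of positive dimension is compact.*

We do not settle the question of [10] whether every compact orbifold has a closed geodesic (see 5.3.3).

The proof studies the filling length of short loops. If there is no short closed geodesic, every short loop can be shrunk without increasing its length. Along the way its filling length takes roughly all smaller values. So one short loop of large filling length produces many loops, each almost shortest for its own filling length. The main step, 5.1.1, bounds the number of such loops by an induction on scales. Once filling lengths are bounded, a sweepout by short loops exists, and Morse theory gives a short closed geodesic after all.

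Several ingredients are borrowed. The induction on scales is modelled on Gromov's Betti number theorem [6]. The passage from filling lengths to sweepouts is due to Nabutovsky and Rotman [15]; we give a proof suited to our setting. Contraction by the gradient flow of the distance from a sphere appears in Mitsuishi–Yamaguchi [12]. The reduction to strata follows [4] and [11], and Lemma 5.3.2 is close to Fujioka's bounds for extremal subsets [5].

The paper is organized as follows. Section 2 recalls definitions and introduces the filling length. Section 3 develops Morse theory for Lipschitz loops in an Alexandrov space. Section 4 studies the compression of balls by gradient flows. Section 5 proves the theorems.

## 2. Basic definitions

### 2.1 Alexandrov spaces

Throughout, $X$ is a compact $n$-dimensional Alexandrov space of curvature $\ge-1$. We write $|xy|$ for the distance and $B(x,r)$ for the closed ball. Scaling up preserves the curvature bound, so we may and do assume
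$$1\le\operatorname{diam}X\le D .$$
It then suffices to bound lengths by a function of $n$ and $D$.

We use the following standard facts [1], [2].

**2.1.1.** A ball of radius $r\le D$ is covered by balls of radius $\theta r$ centred in it, whose number is bounded in terms of $n$, $D$ and $\theta$.

**2.1.2.** The space of directions at a point is compact, and directions of shortest paths are dense in it. There is $N=N(n)\ge2$ such that it contains at most $N$ directions with pairwise angles $\ge\pi/4$.

**2.1.3.** If $X$ has a boundary, its double is an Alexandrov space of curvature $\ge-1$ without boundary [17]. If $X$ has no boundary, then $H^n(X;\mathbb Z/2)\neq0$ [8].

### 2.2 Gradient flows

Our reference is [19, §§1–2]. Let $\lambda\in\mathbb R$. A locally Lipschitz function $f$ on an open set is *$\lambda$-concave* if $f(\gamma(s))-\lambda s^2/2$ is concave along every unit speed geodesic $\gamma$. If $X$ has a boundary, this is required of the pull-back of $f$ to the double.

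Such a function has a gradient flow $\Phi^\tau$, $\tau\ge0$. The speed of a gradient curve is at most the Lipschitz constant of $f$. As long as the shortest paths involved stay in the domain of $f$, the map $\Phi^\tau$ is $e^{\lambda\tau}$-Lipschitz, and a gradient curve $\alpha$ satisfies
$$\frac{d^+}{d\tau}\,|y\,\alpha(\tau)|\le\frac{f(\alpha(\tau))-f(y)}{|y\,\alpha(\tau)|}+\frac\lambda2\,|y\,\alpha(\tau)|. \tag{2.2.1}$$

Let $\gamma$ be a Lipschitz curve and $h\ge0$ a Lipschitz function. Then the curve $s\mapsto\Phi^{h(s)}(\gamma(s))$ is Lipschitz, and almost everywhere the square of its speed is at most
$$e^{2\lambda h}\big(|\gamma'|^2+2h'\,(f\circ\gamma)'+|\nabla f|^2h'^2\big). \tag{2.2.2}$$

Let $R\le1$. The distance from a closed set is $(3/R)$-concave where it is $\ge R/2$, since $\coth(R/2)\le3/R$. Suppose that $|wa|\ge R$ and $|wz|\le R/2$, and that shortest paths from $w$ to $a$ and to $z$ make an angle $\theta$. The first variation inequality then gives
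$$|za|\le|wa|-|wz|\cos\theta+\frac3{2R}|wz|^2. \tag{2.2.3}$$

### 2.3 Quasigeodesics

A curve $\gamma$ is a *quasigeodesic* if, for every $\lambda\in\mathbb R$ and every $\lambda$-concave $f$, the function $f(\gamma(s))-\lambda s^2/2$ is concave on each interval where it is defined. Quasigeodesics are automatically parametrized by arc length, and in a Riemannian manifold they are exactly the unit speed geodesics ([18], [19, §5]).

A *closed quasigeodesic of length $L>0$* is an $L$-periodic quasigeodesic $\mathbb R\to X$. By definition, quasigeodesics of the double project to quasigeodesics of $X$.

### 2.4 The filling length

**2.4.1. Paths.** A *path* is a $1$-Lipschitz map $c:[0,\ell]\to X$. We call $|c|=\ell$ its *duration*; it is an upper bound for the length. A *loop* is a closed path, based at $c(0)$. Durations add under concatenation. Paths converge if their durations converge and the maps, extended as constants beyond their end, converge uniformly.

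We write $c\sim_Sc'$ if $c$ and $c'$ are joined by a continuous family of paths of duration $\le S$ with fixed endpoints. For fixed $S$ this relation is transitive. The *filling length* of a loop is
$$\operatorname{fl}(c)=\inf\{S:\ c\sim_S\text{the path of duration }0\}\in[\,|c|,\infty].$$

A *mild deformation* of a set $B\subset X$, of duration $\tau_0$, is a family of $2$-Lipschitz maps $\Phi_\tau:B\to X$, $0\le\tau\le\tau_0$, starting with the inclusion and with $1$-Lipschitz tracks. It carries a loop $c$ in $B$ to the loop $c^*(s)=\Phi_{\tau_0}(c(s/2))$, of duration $2|c|$.

**2.4.2. Lemma.**

(a) *If $\operatorname{fl}(\beta\beta'^{-1})<S$, then $\alpha\beta\gamma\sim_{S+|\alpha\beta'\gamma|}\alpha\beta'\gamma$.*

(b) *For a mild deformation, $\operatorname{fl}(c)\le\operatorname{fl}(c^*)+2\tau_0$ and $\operatorname{fl}(c^*)\le\operatorname{fl}(c)+|c|+4\tau_0$.*

(c) *Suppose that two loops $c,c'$, rescaled to $[0,1]$, are at uniform distance $\le\eta$. Then there is a loop $q$, based at a point of $c$, with $|q|\le4\eta$ and*
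$$\operatorname{fl}(c)\le\max\big(\operatorname{fl}(c'),\operatorname{fl}(q)\big)+|c|+|c'|+2\eta .$$
*If $c'$ is the trivial loop at $x$, then $q$ can be chosen in $B(x,\eta)$.*

*Proof.* (a) We have $\beta\sim\beta\beta'^{-1}\beta'\sim\beta'$, both through paths of duration $\le S+|\beta'|$. Now add $\alpha$ and $\gamma$.

(b) Inserting and cancelling backtracks shows that conjugation by a path $\alpha$ changes the filling length by at most $2|\alpha|$. Let $\alpha$ be the track of $c(0)$. Slowing $c$ down and then following the deformation gives $c\sim_{2|c|+2\tau_0}\alpha c^*\alpha^{-1}$. Both inequalities follow, using $\operatorname{fl}(c)\ge|c|$ and $\operatorname{fl}(c^*)\ge2|c|$.

(c) Cut $c$ and $c'$ at corresponding parameters into arcs $c_i,c'_i$ of duration $\le\eta$, for $0\le i<m$. Join corresponding cut points by shortest paths $\rho_i$, with $\rho_m=\rho_0$. Put
$$P_i=c_0\cdots c_{i-1}\,\rho_i\,c'_i\cdots c'_{m-1}\,\rho_0^{-1}.$$
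These loops have duration $\le|c|+|c'|+2\eta$, and $P_0=\rho_0c'\rho_0^{-1}$, $P_m=c\rho_0\rho_0^{-1}$. Consecutive ones are related as in (a), by the loop $q_i=c_i\rho_{i+1}c_i'^{-1}\rho_i^{-1}$. Take for $q$ the $q_i$ of largest filling length and use transitivity. $\square$

The error in (c) does not depend on the number $m$ of arcs. This is what allows arbitrarily small $\eta$.

## 3. The space of Lipschitz loops

In this section $X$ has no boundary. Let $\Lambda_\ell$ be the space of $\ell$-Lipschitz maps $\mathbb R/\mathbb Z\to X$ with the uniform metric. It is compact.

### 3.1 The deformation lemma

**3.1.1. Proposition.** *Let $0<a<b$. If no closed quasigeodesic has length in $[a,b]$, then the identity of $\Lambda_b$ is homotopic, within $\Lambda_b$, to a map into $\Lambda_a$.*

*Proof.* Fix $L\in[a,b]$. Let $Z$ be the compact space of pairs $(\gamma,\ell)$ with $L/2\le\ell\le2L$ and $\gamma\in\Lambda_\ell$.

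*Local deformations.* Let $\gamma_0\in\Lambda_L$. The curve $s\mapsto\gamma_0(s/L)$ is not a quasigeodesic. So there are a $\lambda$-concave function $f$ and a smooth function $\psi\ge0$ on $\mathbb R/\mathbb Z$, with $\gamma_0(\operatorname{supp}\psi)$ in the domain of $f$, such that
$$I(\gamma,\ell)=\int_0^1\big(\lambda\ell^2\psi-\psi''\,f\circ\gamma\big)\,ds$$
is negative at $(\gamma_0,L)$. On a small neighbourhood $U$ of this point, $I$ stays below a negative constant, and $\gamma(\operatorname{supp}\psi)$ stays in a fixed compact subset of the domain of $f$.

For $(\gamma,\ell)\in U$ and small $\tau\ge0$, put $\gamma_\tau(s)=\Phi^{\tau\psi(s)}(\gamma(s))$, where $\Phi$ is the gradient flow of $f$. Set $u=\lambda\ell^2\psi+\psi'(f\circ\gamma)'$. By (2.2.2), the squared speed of $\gamma_\tau$ is at most $\ell^2+2\tau u+O(\tau^2)$, uniformly on $U$. Hence, for a constant $K$, its speed is at most
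$$v=\ell+\tau u/\ell+K\tau^2 ,$$
and $v\ge\ell/2$ for small $\tau$.

Integration by parts shows that $V(s)=\int_0^sv$ depends continuously on $(\gamma,\ell,\tau)$, although $v$ need not. It also gives
$$V(1)=\ell+\tau I(\gamma,\ell)/\ell+K\tau^2\le\ell-\kappa\tau$$
for small $\tau$ and some $\kappa>0$. Reparametrizing $\gamma_\tau$ by the inverse of $V/V(1)$ gives a $V(1)$-Lipschitz loop. We obtain a continuous deformation $H^\tau:U\to Z$, with $H^0$ the inclusion. It moves points by $O(\tau)$ and lowers $\ell$ by at least $\kappa\tau$.

*Gluing.* Cover $\Lambda_L\times\{L\}$ by finitely many such sets $U_i$, with deformations $H_i$ and a common $\kappa$. Choose continuous functions $\chi_i\ge0$, compactly supported in $U_i$, whose sum is $1$ near $\Lambda_L\times\{L\}$. By compactness the sum is $1$ whenever $\ell$ is close enough to $L$.

To a point $z\in Z$ apply the $H_i$ one after the other, for the times $\tau\chi_i(z)$. This is defined for all $\tau$ up to some $\tau_1>0$, since points move only by $O(\tau)$. It never increases $\ell$, and for $\ell$ near $L$ it lowers $\ell$ by at least $\kappa\tau$. So there is $\delta>0$ such that, for every $\ell\in[L-\delta,L+\delta]$, the space $\Lambda_\ell$ deforms within itself into $\Lambda_{L-\delta}$.

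Finally, take for $L$ the infimum of the numbers $\ell\in[a,b]$ such that $\Lambda_b$ deforms within itself into $\Lambda_\ell$. The last statement shows that $L=a$ and that the infimum is attained. $\square$

### 3.2 Shortening families of loops

**3.2.1. Proposition** (after [15]). *Suppose that $\operatorname{fl}(c)<S$ for every loop with $|c|\le3D$. Let $K$ be a finite $k$-dimensional polyhedron. Then every Lipschitz map $\Gamma:K\times\mathbb R/\mathbb Z\to X$ is homotopic to a map given by a continuous family $K\to\Lambda_L$, where $L=(k+1)(2S+5D)$.*

*Proof.* Realize $K$ in a Euclidean space, and regard $\Gamma$ as an $A$-Lipschitz map on $K\times[0,1]$. The image of a straight segment of length $d$ is then a path of duration $Ad$. Write $\gamma_u[a,b]$ for the image of $\{u\}\times[a,b]$.

Subdivide $K$, and choose $0=s_0<\dots<s_m=1$, so that the product of each closed star with each $[s_i,s_{i+1}]$ has diameter $\le D/A$. Fix $p\in X$.

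Let $v$ be a vertex, and let $\alpha_i$ be a shortest path from $p$ to $\Gamma(v,s_i)$. By 2.4.2(a),
$$\alpha_i\,\gamma_v[s_i,s_{i+1}]\sim_{S+D}\alpha_{i+1}.$$
Let $s$ run over $[s_i,s_{i+1}]$. During the first half, extend $\alpha_i$ along $\gamma_v$; during the second half, perform this homotopy. We get a continuous family of paths from $p$ to $\Gamma(v,\varphi(s))$, where $\varphi$ preserves each $[s_i,s_{i+1}]$.

For $u$ in the closed star of $v$, append the image of the segment from $(v,\varphi(s))$ to $(u,s)$. The result is a path $\sigma^v_{u,s}$ from $p$ to $\Gamma(u,s)$. It depends continuously on $(u,s)$ and has duration $\le S+2D$.

Order the vertices. For $u\in K$, cut $[0,1]$ into consecutive intervals $[a_v,b_v]$ whose lengths are the barycentric coordinates of $u$. We deform the piece $\gamma_u[a_v,b_v]$ with a parameter $\theta\in[0,2]$, keeping its endpoints fixed.

- For $0\le\theta\le1$, we precede it by a trip back and forth along the final fraction $\theta$ of $\sigma^v_{u,a_v}$.
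- For $1\le\theta\le2$, we use $(\sigma^v_{u,a_v})^{-1}\,\sigma^v_{u,s}\,\gamma_u[s,b_v]$, with $s=a_v+(\theta-1)(b_v-a_v)$.

Stop the deformation at $\theta_v=2\min\big(1,A(b_v-a_v)/D\big)$. This depends continuously on $u$ and vanishes with the barycentric coordinate, so the concatenated pieces give a homotopy of $\Gamma$.

At the end, either $\theta_v=2$ and no part of $\gamma_u$ remains in the piece, or the remaining part has duration $<D$. So each piece has duration $\le2S+5D$. At most $k+1$ pieces are nontrivial. $\square$

## 4. Compression of balls

In this section $X$ may have a boundary.

### 4.1 Radial points

**4.1.1. Definition.** For $y\in X$ and $0<R\le1/2$, let $f_{y,R}$ be the distance from the set $\{a:|ya|\ge R\}$. This set is nonempty, and $f_{y,R}(y)=R$. A point $z$ is *$(y,R)$-radial* if
$$f_{y,R}(z)\le R-|yz|/2 .$$

The function $f_{y,R}$ is $1$-Lipschitz, and it is $(3/R)$-concave on $B(y,R/2)$. So (2.2.1) has the following consequence.

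**4.1.2.** *At a $(y,R)$-radial point $z$ with $0<|yz|\le R/500$, the gradient flow of $f_{y,R}$ decreases the distance from $y$ at a rate of at least $0.49$.*

**4.1.3. Lemma** (cf. [12]). *Every sufficiently small ball $B(y,r)$ about a given point $y$ is contracted to $y$, within itself, by a mild deformation of duration $3r$. Consequently:*

(a) *there is $\delta_X\in(0,1]$ such that $|c|\le\delta_X$ implies $\operatorname{fl}(c)\le1$;*

(b) *every continuous map from a finite polyhedron to $X$ is homotopic to a Lipschitz map, and sufficiently close maps from a given polyhedron are homotopic.*

*Proof.* Choose finitely many shortest paths from $y$ whose directions are $\pi/4$-dense, and choose $R\le1/2$ smaller than their lengths. By (2.2.3), every point of $B(y,R/500)$ is $(y,R)$-radial. For $r\le R/500$, the flow of $f_{y,R}$ for time $3r$ is the required deformation, by 4.1.2.

Assertion (a) follows from 2.4.2(b) and compactness. Assertion (b) follows by the usual induction over the skeleta of a fine triangulation, coning with these Lipschitz contractions. $\square$

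The number $\delta_X$ depends on $X$. It will not enter any of our bounds.

### 4.2 Incompressible balls

**4.2.1. Definition.** Let $r\le R/1000$. The ball $B(x,r)$ is *$R$-compressible* if there is $y\in B(x,r)$ such that every $z$ with $r/2\le|yz|\le2r$ is $(y,R)$-radial. Otherwise it is *$R$-incompressible*.

A *compression* is a mild deformation obtained by composing finitely many gradient flows of distance functions. The trivial deformation is allowed.

**4.2.2. Lemma.** *Let $R\le1/2$, $\rho=R/1000$ and $y\in X$. One of the following holds.*

(a) *Compressions of duration $\le8\rho$ move $B(y,\rho)$ into balls of arbitrarily small radius.*

(b) *A compression of duration $\le8\rho$ moves $B(y,\rho)$ into an $R$-incompressible ball $B(x,r)$ with $r\le\rho$ and $|xy|\le2\rho$.*

*Proof.* Suppose that $B(x,r)$ is $R$-compressible, with $y'$ as in the definition. By 4.1.2, the flow of $f_{y',R}$ for time $4r$ maps $B(x,r)\subset B(y',2r)$ into $B(y',r/2)$.

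Start with $B(y,\rho)$ and repeat this step as long as possible. The radii halve at each step. So the total time is at most $8\rho$, the centre moves by at most $2\rho$, and all Lipschitz constants are at most $e^{24\rho/R}<2$. If the process stops we have (b), and otherwise (a). $\square$

**4.2.3. Towers.** Put $\varepsilon=10^{-4}/D$. A *tower of height $m$* consists of balls $B_k=B(x_k,r_k)$ and points $y_k\in B_k$, for $0\le k\le m$. We require $r_0=D$, so that $B_0=X$, and for $k\ge1$:

- $r_k\le\varepsilon r_{k-1}$ and $|x_ky_{k-1}|\le2\varepsilon r_{k-1}$;
- $B_k$ is $R_k$-incompressible, where $R_k=1000\,\varepsilon r_{k-1}$.

Thus case (b) of 4.2.2, applied to $B(y_m,\varepsilon r_m)$, increases the height of a tower by one.

**4.2.4. Lemma.** *Every tower has height at most $N$.*

*Proof.* Put $w=y_m$ and $e_k=4\varepsilon r_k$. Since $|y_ky_{k+1}|\le3\varepsilon r_k$, we have $|wy_k|\le e_k$.

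For $1\le k\le m$, incompressibility gives a point $z_k$ with $r_k/2\le|y_kz_k|\le2r_k$ which is not $(y_k,R_k)$-radial. Then
$$0.49\,r_k\le|wz_k|\le2.01\,r_k .$$
Choose a shortest path from $w$ to each $z_k$.

Let $1\le i<k$. We have $|wz_i|\ge0.49\,r_{k-1}\ge4.9\,R_k$. So the chosen path to $z_i$ contains a point $a$ with $|wa|=R_k+e_k$, and $|y_ka|\ge R_k$. Since $z_k$ is not radial,
$$|z_ka|>R_k-\tfrac12|y_kz_k|\ge|wa|-\tfrac32e_k-\tfrac12|wz_k|\ge|wa|-0.51\,|wz_k| .$$
Let $\theta$ be the angle at $w$ between the paths to $z_i$ and $z_k$. As $|wz_k|\le0.003\,R_k$, inequality (2.2.3) gives $\cos\theta\le0.52$. So the $m$ directions have pairwise angles $\ge\pi/4$, and $m\le N$ by 2.1.2. $\square$

## 5. Existence of short geodesics

### 5.1 A bound for the filling length

**5.1.1. Theorem.** *There is $S=S(n,D)$ with the following property. If $X$ has no boundary and no closed quasigeodesic of length $\le3D$, then $\operatorname{fl}(c)<S$ for every loop with $|c|\le3D$.*

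*Proof.* Put
$$E_0=2^{N+4}D,\qquad E=3E_0,\qquad T_j=4(N+2)E\,j .$$
Suppose that some loop of duration $\le3D$ has filling length $>T_J$. We shall bound $J$ in terms of $n$ and $D$.

For $1\le j\le J$ let
$$F_j=\inf\{\,|c|:\operatorname{fl}(c)>T_j\}.$$
Then $\delta_X\le F_j\le3D$, and
$$|c|<F_j\quad\Longrightarrow\quad\operatorname{fl}(c)\le T_j. \tag{5.1.2}$$

We shall construct a tower, together with sets $J_k\subset\{1,\dots,J\}$. At level $k$ there will be, for each $j\in J_k$, a loop $c_j$ in $B_k$ with
$$|c_j|\le2^{k+1}F_j,\qquad|\operatorname{fl}(c_j)-T_j|\le(k+1)E. \tag{5.1.3}$$
For $k\le N$, all the error terms in 2.4.2(b),(c) that occur below are at most $E_0$.

*Level $0$.* Let $J_0=\{1,\dots,J\}$. For each $j$ choose a loop of duration $\ell\le\min(2F_j,3D)$ and filling length $>T_j$. By 3.1.1 it can be deformed within $\Lambda_\ell$ to a loop of arbitrarily small diameter. This is the only use of the hypothesis on quasigeodesics.

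Regard the loops of this deformation as loops of duration $\ell$. Select a finite sequence of them, followed by a trivial loop, in which consecutive terms are $\delta_X/4$-close. By 2.4.2(c) and 4.1.3(a), the filling length drops by at most $E_0$ from one term to the next.

Let $c_j$ be the last term with filling length $>T_j$. Then $\operatorname{fl}(c_j)\le T_j+E_0$, so (5.1.3) holds.

*From level $k\le N$ to level $k+1$.* Write $r=r_k$. We proceed in four steps.

**Step 1.** Suppose $F_j>4r$. Apply 2.4.2(c) to $c_j$ and the trivial loop at $x_k$. We get a loop $q$ in $B_k$ with $|q|\le4r<F_j$ and $\operatorname{fl}(q)\ge\operatorname{fl}(c_j)-E_0$. By (5.1.2), also $\operatorname{fl}(q)\le T_j$. Replace $c_j$ by $q$.

If $F_j\le4r$, leave $c_j$ unchanged. Now all the loops lie in $B_k$ and have duration $\le2^{k+3}r$.

**Step 2.** Put $\eta=2^{-k-4}\varepsilon r$. If $F_j\le4\eta$, then $|c_j|\le\varepsilon r/2$, and we leave $c_j$ unchanged.

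Consider the other loops, rescaled to $[0,1]$. They are $2^{k+3}r$-Lipschitz curves in $B_k$. By 2.1.1, applied at a bounded number of parameter values, they fall into at most $M=M(n,D)$ classes of diameter $\le\eta$.

Let $i$ be the smallest index in a class, and $j$ another index in it. By (5.1.3) and Step 1,
$$\operatorname{fl}(c_j)-\operatorname{fl}(c_i)\ge T_j-T_i-2(N+2)E>E_0 .$$
So 2.4.2(c), applied to $c_j$ and $c_i$, gives a loop $q$ based in $B_k$ with
$$|q|\le4\eta<F_j,\qquad\operatorname{fl}(q)\ge\operatorname{fl}(c_j)-E_0 .$$
Again $\operatorname{fl}(q)\le T_j$ by (5.1.2). Replace $c_j$ by $q$, and then discard the smallest index of each class.

We have lost at most $M$ indices. All remaining loops are based in $B_k$ and have duration $\le\varepsilon r/2$. They still satisfy $|c_j|\le2^{k+1}F_j$, and the error in the filling length has grown by at most $2E_0$.

**Step 3.** Cover $B_k$ by at most $P=P(n,D)$ balls of radius $\varepsilon r/2$ centred in $B_k$. Choose one, with centre $y_k$, that contains the base points for the largest number of indices. Let $J_{k+1}$ be the set of these indices. The corresponding loops lie in $B(y_k,\varepsilon r)$, and
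$$\#J_{k+1}\ge(\#J_k-M)/P. \tag{5.1.4}$$

**Step 4.** Suppose that $J_{k+1}$ is nonempty, and apply 4.2.2 to $B(y_k,\varepsilon r)$.

In case (a), a loop $c_j$ is moved into a ball of radius $\le\delta_X/4$. By 2.4.2(b),(c) and 4.1.3(a), this gives $\operatorname{fl}(c_j)\le1+2E_0$. That is impossible, because $\operatorname{fl}(c_j)\ge T_1-(N+2)E$.

So case (b) holds, and it provides the ball $B_{k+1}$. Replace each $c_j$ by its image $c_j^*$. Durations double, and filling lengths change by at most $E_0$. Hence (5.1.3) holds at level $k+1$.

*Conclusion.* If $J$ is large enough in terms of $M$, $P$ and $N$, then (5.1.4) shows that $J_1,\dots,J_{N+1}$ are all nonempty. We then obtain a tower of height $N+1$, contradicting 4.2.4. Fix such a $J$, depending only on $n$ and $D$, and put $S=T_J+1$. $\square$

### 5.2 Closed geodesics and quasigeodesics

*Proof of Theorems A and B.* Passing to the double at most doubles the diameter, so we may assume that $X$ has no boundary. Let $S$ be as in 5.1.1 and put
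$$L=n(2S+5D).$$
Suppose that $X$ has no closed quasigeodesic of length $\le L$.

By 5.1.1, every loop of duration $\le3D$ has filling length $<S$. Such loops generate the fundamental group, so $X$ is simply connected. By 2.1.3 and the Hurewicz theorem there is $m$, with $2\le m\le n$, and a map $S^m\to X$ that is nonzero on $H_m(\,\cdot\,;\mathbb Z)$. Compose it with a map $S^{m-1}\times S^1\to S^m$ of degree one. By 4.1.3(b) we obtain a Lipschitz map
$$\Gamma:S^{m-1}\times\mathbb R/\mathbb Z\to X$$
that is nonzero on $H_m$.

By 3.2.1, $\Gamma$ is homotopic to a family of loops in $\Lambda_L$. By 3.1.1, it is then homotopic to a family in $\Lambda_a$, for any $a>0$. For small $a$, such a family is homotopic to the family of its base points, by 4.1.3(b). So up to homotopy $\Gamma$ factors through $S^{m-1}$, and it vanishes on $H_m$.

This contradiction proves Theorem B. Theorem A follows by 2.3. $\square$

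### 5.3 Closed geodesics on orbifolds

Let $Q$ be a compact Riemannian $n$-orbifold with sectional curvature $\ge-1$ and diameter $\le D$. Its underlying space $|Q|$ is an Alexandrov space of curvature $\ge-1$. As in [10], write $Q=\mathcal G\backslash Y$, where $Y$ is the disjoint union of the uniformizing charts and $\mathcal G$ is the groupoid of germs of changes of charts. The isotropy group of $x\in Y$ is $\mathcal G_x$.

**5.3.1. The orbifolds $Q_m$.** For $0\le m<n$, let $Y_m$ be the set of pairs $(x,V)$, where $V\subset T_xY$ has dimension $m$ and is the fixed subspace of a subgroup of $\mathcal G_x$. Over a chart, $Y_m$ is the disjoint union of the distinct $m$-dimensional components of the fixed sets of subgroups. These components are totally geodesic.

The germs induced by $\mathcal G$ on $Y_m$ define a compact Riemannian orbifold $Q_m$, possibly disconnected, with sectional curvature $\ge-1$. A closed geodesic of $Q_m$ gives a closed geodesic of $Q$ of the same length. We declare different components of $Q_m$ to be at infinite distance.

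**5.3.2. Lemma.** *There is $W(n,D)$ such that every subset of $|Q_m|$ with pairwise distances $>1$ has at most $W(n,D)$ points. In particular, each component of $Q_m$ has diameter $\le2W(n,D)$.*

*Proof.* We use induction on $n$. After scaling up, we may assume $\operatorname{diam}Q\ge1$.

The tracks of a compression of $|Q|$ lift to curves of the same length in $|Q_m|$. Indeed, in a chart a distance function pulls back to an invariant semiconcave function, whose gradient curves project to gradient curves. By uniqueness, its flow commutes with the group of the chart, so it preserves every fixed submanifold.

Take a finite subset of $|Q_m|$ with pairwise distances $>1$. We build a tower in $|Q|$. At level $k$, cover $B_k$ by at most $P(n,D)$ balls of radius $\varepsilon r_k$ centred in it. Keep the points lying over the most populated of these balls. Apply 4.2.2 to that ball, and in case (b) move the points along the lifted tracks.

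By 4.2.4, case (a) occurs after at most $N+1$ selections. At that time a fraction at least $P^{-N-1}$ of the points remains. A last compression moves them over an arbitrarily small ball of $|Q|$. By compactness, this ball lies in the image of a normal coordinate ball of radius $\le1/10$, centred at some $x$ and with group $\mathcal G_x$. In these coordinates the fixed sets are linear, so each point can be moved radially in $|Q_m|$ to a point $(x,V_j)$.

In total each point has moved by less than $1/2$. So the subspaces $V_j$ lie in distinct $\mathcal G_x$-orbits.

If $m=0$, there is only one such subspace; this covers the case $n=1$. If $m\ge1$, the unit spheres of the $V_j$ determine distinct components of $(S^{n-1}/\mathcal G_x)_{m-1}$. By induction there are at most $W(n-1,\pi)$ of them. The first assertion follows.

For the second, take points spaced $2$ apart along a shortest path. $\square$

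*Proof of Theorem C.* As before, it suffices to bound the length in terms of $n$ and $D$.

Suppose first that $n$ is odd, and use induction on $n$. Passing to the orientation cover multiplies the diameter by at most $4$, so we may assume that $Q$ is oriented. If $Q$ is a manifold, apply Theorem A; this includes the case $n=1$. Otherwise some isotropy group contains a nontrivial element of $SO(n)$. Its fixed subspace has odd dimension $m<n$, so $Q_m$ is nonempty. By 5.3.2 and the induction hypothesis, $Q_m$ has a closed geodesic of length bounded in terms of $n$ and $D$. Hence so does $Q$.

If $Q$ has a stratum of odd dimension $m<n$, apply the case just proved to a component of $Q_m$.

Finally, suppose that $Q$ has a compact stratum of dimension $m\ge1$. If $m=n$, then $Q$ is a manifold. If $m<n$, consider the pairs $(x,V)$ with $x$ over the stratum and $V$ the fixed subspace of $\mathcal G_x$. They form a component of $Q_m$, and this component is a closed manifold. Apply 5.3.2 and Theorem A. $\square$

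**5.3.3. Remark.** Theorem C does not cover even-dimensional orbifolds with isolated singular points. By [11], the existence question of [10] reduces to that case, with an infinite torsion fundamental group. Infinite finitely presented torsion groups have now been constructed [16], so the question cannot be dismissed on that ground. Our argument fails there at 4.1.3(a), since an arbitrarily short orbifold loop may represent a nontrivial isotropy element.
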